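\documentclass{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,microtype,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FPdim}{\mathrm{FPdim}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SL}{\mathrm{SL}}
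\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\diag}{\mathrm{diag}}

\begin{document}

\title[Blocks of Drinfeld Centers]{Blocks of Drinfeld Centers and Integral Fusion Categories \\ \tiny Arithmetic obstructions for categorification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We develop a block theory for modular categories and apply it to the question whether every fusion category of integer dimension is weakly group-theoretical.
We show that the $p'$-part of the twist is constant on each $p$-block, and that the $p$-blocks are the connected components of the $p$-primary factor of the $S$-matrix.
We deduce that a fusion category is weakly group-theoretical if its Frobenius-Perron dimension is an integer dividing $6p^aq^br$ or $12p^aq^b$, where $p,q,r$ are primes and $r\geq 5$, or is an integer less than $1260$.
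A simple integral fusion category whose dimension is divisible exactly once by $2$, or exactly once by $3$, comes from a finite simple group.
The interpolated character ring of $\PSL(2,q)$ has a complex categorification if and only if $q$ is a prime power, which answers a question of Liu, Palcoux and Ren over $\bC$.
The proofs use neither unitarity nor computer calculations.
\end{abstract}

\maketitle

\section{Introduction}

Etingof, Nikshych and Ostrik introduced weakly group-theoretical fusion categories in \cite{ENO11}. These are the categories obtained from finite groups by extensions and Morita equivalences. Every known fusion category of integer Frobenius-Perron dimension is of this kind. They proved that this is always so in dimensions $p^aq^b$, $pqr$ and $60$, hence in all dimensions less than $84$. Dong, Natale and Vendramin proved the weaker Frobenius property in dimensions less than $120$ \cite{DNV15}. Natale treated non-degenerate braided categories of dimension $p^aq^bc$ with $c$ square-free \cite{Nat14}. Since the dimension of a Drinfeld center is a square, her theorem does not reach an unbraided category with three prime divisors.

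Liu, Palcoux and Wu looked for a counterexample among simple integral fusion rings \cite{LPW21}. Their Schur product criterion excludes a unitary categorification for $28$ of the $30$ non group-like rings in their list. Liu, Palcoux and Ren excluded the other two \cite{LPR22}. They also found that one of these is the case $q=6$ of an infinite family $\cR_q$, obtained by letting $q$ be any integer in the character table of $\PSL(2,q)$ \cite{LPR23}. The rings $\cR_q$ pass the Schur product criterion and all the other criteria tested there. For the classification in small rank, see \cite{ABDP25}.

Three questions lie behind this line of work:
\begin{itemize}
\item Is every fusion category of integer dimension weakly group-theoretical \cite[Question 2]{ENO11}?
\item Can a simple integral fusion ring that does not come from a group be categorified \cite{LPW21}?
\item Can $\cR_q$ be categorified for some $q$ that is not a prime power \cite[Question 1.1]{LPR23}?
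\end{itemize}

We work over $\bC$ and answer the third question completely. We do not settle the first two in general. We answer them for the following dimensions $D$, where $p,q,r$ are primes, $r\geq5$, and $a,b\geq 0$ are arbitrary.
$$\begin{array}{c|c|c}
\text{category} & \text{dimension} & \text{conclusion} \\ \hline
\text{any} & D \mid 6p^aq^br,\quad D\mid 12p^aq^b,\quad\text{or}\quad D<1260 & \text{weakly group-theoretical} \\ \hline
\text{simple integral} & D\equiv 2 \bmod 4 \quad\text{or}\quad D\equiv \pm3 \bmod 9 & \text{pointed or } \Rep(G)
\end{array}$$
The first row includes all dimensions $p^aq^br$. In the second row the other prime divisors of $D$ are unrestricted. Our tool is an analogue of Brauer's block theory for the Drinfeld center.

In \S\ref{Sec: Modular}, we recall the facts about modular data that we need, and factor the inverse $S$-matrix into commuting unitaries $w_p$, one for each prime.

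In \S\ref{Sec: Blocks}, we put two simple objects of the center in the same $p$-block when their characters are congruent modulo a prime over $p$. Theorem~\ref{thm:blocks} says that the $p'$-part of the twist is constant on $p$-blocks, that $w_p$ is integral away from $p$, and that the $p$-blocks are the connected components of $w_p$. It holds for every modular category, integral or not. It gives block orthogonality and a version of Frobenius' theorem on the equation $g^n=1$. The proof starts by reducing Frobenius-Schur indicators modulo $p$. This idea comes from the proofs of Cauchy's theorem by Kashina, Sommerh\"auser and Zhu \cite{KSZ06}, Ng and Schauenburg \cite{NS07}, and Bruillard, Ng, Rowell and Wang \cite{BNRW16}. They apply it to a prime that does not divide the order of the twist, and we apply it to the primes that do.

In \S\ref{Sec: Once}, we study the principal block at a prime that divides the dimension of an integral fusion category exactly once. When this prime is $2$ or $3$, we find a nontrivial Tannakian subcategory of the center. In \S\ref{Sec: Three}, we reach the same conclusion in dimensions $p^aq^br$ and $4p^aq^b$. The models for these two sections are the work of Brauer \cite{Bra42} and of Brauer and Tuan \cite{BT45} on finite groups, and the categorical form of Burnside's argument in \cite[\S7]{ENO11}.

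In \S\ref{Sec: Application}, we prove the results in the table (Theorems~\ref{thm:wgt} and~\ref{thm:simple}). We then derive a categorification criterion on the formal codegrees of an integral fusion ring, and use it to show that $\cR_q$ is categorifiable only for prime powers $q$ (Theorem~\ref{thm:psl}).

\tableofcontents

\section{Modular Data of Drinfeld Centers}\label{Sec: Modular}

In this section, we fix notation and separate the modular data into primary parts. We refer to \cite{EGNO15} for the general theory.

\subsection{Notation and Known Results}

Let $\cC$ be a spherical fusion category over $\bC$ of global dimension $D$. Its Drinfeld center $\cZ$ is a modular category of dimension $D^2$, and both Gauss sums of $\cZ$ are equal to $D$ \cite{Mug03a}. Let $\cI$ be the set of isomorphism classes of simple objects of $\cZ$, with dimensions $d_V$ and twists $\theta_V$. Put
$$S_{VW}=\mathrm{tr}(c_{W,V^*}c_{V^*,W}),\qquad s=D^{-1}S,\qquad t=\diag(\theta_V).$$
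Let $N$ be the order of $t$, and let $F=\bQ(\zeta_N)$.

Let $K=\bZ^{\cI}$ be the Grothendieck ring of $\cZ$, and write $K_R=K\otimes R$ for a ring $R$. Matrices indexed by $\cI$ act on $K_\bC$, so that $MV$ is the column of $M$ indexed by $V$. We write $L_x$ for the matrix of multiplication by $x$. Thus $(L_X)_{VW}=\dim\Hom(V,X\otimes W)$.

The matrix $s$ is symmetric and unitary. We have $(st)^3=s^2$, and $s^2$ is the permutation matrix of $V\mapsto V^*$, which commutes with $t$. The distinct characters of $K$ are given by $\lambda_V(X)=S_{VX}/d_V$, and
$$sL_xs^{-1}=\diag(\lambda_V(x)).$$
The numbers $\lambda_V(X)$ are algebraic integers, so $S_{VW}$ is divisible by $d_V$ and by $d_W$. Also $D/d_V$ is an algebraic integer, because its square is $\sum_X|\lambda_V(X)|^2$. The balancing identity reads
\begin{equation}\label{eq:balancing}
\theta_V\theta_WS_{VW}=\sum_{T\in\cI} \dim\Hom(V^*\otimes W,T)\,d_T\theta_T.
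\end{equation}

\begin{theorem}[Congruence Property, {\cite[Theorems 6.7 and 7.1]{NS10}}]\label{thm:congruence}
The entries of $s$ lie in $F$. The representation of $\SL_2(\bZ)$ given by
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\mapsto s$ and
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)\mapsto t$
factors through $\SL_2(\bZ/N)$.
\end{theorem}

\begin{theorem}[Galois Symmetry, {\cite[Theorem II]{DLN15}}]\label{thm:galois}
For $\sigma\in\Gal(F/\bQ)$ there is a signed permutation matrix $G_\sigma$ such that $\sigma(s)=G_\sigma s$ and $\sigma^2(t)=G_\sigma tG_\sigma^{-1}$.
\end{theorem}

We write $V\mapsto\sigma V$ for the resulting action on $\cI$, so that $\sigma(s_{VW})=\pm s_{\sigma V,W}$ and $\theta_{\sigma V}=\sigma^2(\theta_V)$.

For $X\in\cC$, let $I(X)=\sum_{V\in\cI}\dim\Hom_\cC(V,X)\,V\in K$. The next theorem describes the generalized Frobenius-Schur indicators.

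\begin{theorem}[{\cite[\S2 and Corollary 5.6]{NS10}}]\label{thm:indicators}
Let $X\in\cC$, $V\in\cI$ and $m\geq1$. There is a linear operator on $\Hom_\cC(V,X^{\otimes m})$ whose $m$-th power is the scalar $\theta_V^{-1}$ and whose trace is the $V$-coordinate of $st^mI(X)$.
\end{theorem}

\begin{theorem}[{\cite[Theorems 2.5 and 2.13]{Ost15}}]\label{thm:ostrik}
The simple summands $A_E$ of $A:=I(\one)$ are indexed by the irreducible complex representations $E$ of the Grothendieck ring of $\cC$. The summand $A_E$ has multiplicity $\dim E$, trivial twist and dimension $D/f_E$, where $f_E$ is the formal codegree of $E$. The unit object corresponds to the dimension character.
\end{theorem}

Thus $tA=A$. Theorem~\ref{thm:indicators} with $m=1$ gives $stA=t^{-1}A$, so $sA=A$ as well.

\subsection{Primary Decomposition}

Let $\pi$ be a set of primes, with complement $\pi'$. We write $n_\pi$ for the $\pi$-part of a positive integer $n$. For a root of unity or a matrix $z$ of finite order, we write $z=z_\pi z_{\pi'}$ for its decomposition into powers of $z$ of $\pi$-order and $\pi'$-order. Put
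$$\Theta=s^{-1}ts=sts^{-1}.$$
The relation $tstst=s$ gives
\begin{equation}\label{eq:braid}
tst=\Theta^{-1},\qquad t\Theta t=s^{-1}.
\end{equation}
Note that $\Theta_\pi=L_{\vartheta_\pi}$, where $\vartheta_\pi\in K_F$ is defined by $\lambda_V(\vartheta_\pi)=(\theta_V)_\pi$.

\begin{definition}
We put $w_\pi=t_\pi\Theta_\pi t_\pi$.
\end{definition}

\begin{proposition}\label{prop:primary}
Let $p$ be a prime.
\begin{enumerate}[(1)]
\item For a prime $\ell\neq p$, each of $t_p,\Theta_p$ commutes with each of $t_\ell,\Theta_\ell$. Hence $w_\pi=\prod_{p\in\pi}w_p$ and $s^{-1}=w_\pi w_{\pi'}$.
\item The matrix $w_p$ is symmetric and unitary, and $w_pt_pw_p^{-1}=\Theta_p=t_p^{-1}w_pt_p^{-1}$.
\item The entries of $w_p$ lie in $\bQ(\zeta_{N_p})$.
\end{enumerate}
\end{proposition}

\begin{proof}
We have $\SL_2(\bZ/N)=\prod_p\SL_2(\bZ/N_p)$. The matrices $t$ and $\Theta$ are images of elementary unipotent matrices, whose $p$-parts lie in the factor $\SL_2(\bZ/N_p)$. Together with \eqref{eq:braid}, this gives (1).

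The transpose of $\Theta_p=s^{-1}t_ps$ is $st_ps^{-1}=\Theta_p$. Since $w_{p'}$ commutes with $t_p$, we have $w_pt_pw_p^{-1}=s^{-1}t_ps$. This gives (2).

If $\sigma$ fixes $\zeta_{N_p}$, then $G_\sigma$ commutes with $t_p$, so $\sigma(\Theta_p)=s^{-1}G_\sigma^{-1}t_pG_\sigma s=\Theta_p$. This gives (3).
\end{proof}

\begin{remark}
Splitting the modular representation by primes is a standard device. Schopieray recently used it to bound a submatrix of $s$ indexed by summands of $A$ \cite{Sch26}. He calls that submatrix the dimension block, which is a different use of the word from the one below.
\end{remark}

\section{Blocks}\label{Sec: Blocks}

In this section, we show that the blocks of $K$ at a prime $p$ can be read off from $w_p$. Fix a prime ideal $\fp$ of $\bZ[\zeta_N]$ over $p$, and let $R$ be the localization of $\bZ[\zeta_N]$ at $\fp$. It is a discrete valuation ring. Unless stated otherwise, congruences of numbers, vectors and matrices over $R$ are modulo $\fp$.

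\subsection{Definitions}

\begin{definition}
Two objects $V,W\in\cI$ are in the same \emph{$p$-block} if $\lambda_V(X)\equiv\lambda_W(X)$ for all $X\in\cI$. The block containing $\one$ is the \emph{principal $p$-block}.
\end{definition}

For $B\subseteq\cI$, let $P_B$ be the diagonal projection onto $\bC^B$. Let $\varepsilon_B\in K_F$ be the idempotent with $L_{\varepsilon_B}=s^{-1}P_Bs$. The next lemma is standard.

\begin{lemma}\label{lem:idempotent}
We have $\varepsilon_B\in K_R$ if and only if $B$ is a union of $p$-blocks. If $D/d_V$ is a unit of $R$, then $\{V\}$ is a $p$-block.
\end{lemma}

\begin{proof}
If $\varepsilon_B\in K_R$, then $\lambda_V(\varepsilon_B)\in\{0,1\}$ is constant on blocks. Conversely, let $B$ be a union of blocks. Distinct algebra homomorphisms $K_R\to R/\fp R$ are linearly independent, so there is $x\in K_R$ with $\lambda_V(x)\equiv\lambda_V(\varepsilon_B)$ for all $V$. The powers $x^{p^j}$ converge $\fp$-adically to $\varepsilon_B$, hence $\varepsilon_B\in K_R$. The last statement follows from $\varepsilon_{\{V\}}=(d_V/D)^2\sum_X\lambda_V(X^*)X$.
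\end{proof}

\subsection{A Congruence for the Frobenius Map}

Choose a power $m>1$ of $p$ such that $N_p\mid m$ and $m\equiv1\bmod N_{p'}$. Then $t^m=t_{p'}$. Moreover $z^m\equiv z$ for all $z\in R$, since the residue field is generated by $\zeta_{N_{p'}}$.

\begin{proposition}\label{prop:frobenius}
For every $x\in K_R$, the matrix $w_p^{-1}L_xw_p$ has entries in $R$, and
$$w_p^{-1}L_xw_p\equiv L_{x^m}.$$
\end{proposition}

\begin{proof}
The ring $K$ is commutative, so $x\mapsto x^m$ is $R$-linear modulo $\fp$. We may therefore assume that $x=X\in\cI$.

We apply Theorem~\ref{thm:indicators} to the spherical category $\cZ$ in place of $\cC$. Its center is $\cZ\boxtimes\cZ^{\mathrm{rev}}$ \cite{Mug03a}, with modular data $s\otimes\overline{s}$ and $t\otimes\overline{t}$. Label the simple object $V\boxtimes W^*$ by $(V,W)$. A vector is then a matrix $M$, and the modular data act by $M\mapsto sMs^{-1}$ and $M\mapsto tMt^{-1}$. The vector $I(X)$ becomes $L_X$. The object $V\boxtimes W^*$ has twist $\theta_V\theta_W^{-1}$, and $\Hom(V\otimes W^*,X^{\otimes m})$ has dimension $(L_X^m)_{VW}$.

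Hence the $(V,W)$-entry of
$$M=st_{p'}L_Xt_{p'}^{-1}s^{-1}$$
is a sum of $(L_X^m)_{VW}$ roots of unity, each with $m$-th power $\theta_V^{-1}\theta_W$. So this entry lies in $\bZ[\zeta_N]$, and
$$M_{VW}\equiv (M_{VW})^m\equiv\theta_V^{-1}\theta_W(L_X^m)_{VW}.$$
That is, $tMt^{-1}\equiv L_X^m$. By \eqref{eq:braid} and Proposition~\ref{prop:primary},
$$tst_{p'}=\Theta^{-1}t_p^{-1}=t_pw_p^{-1}\Theta_{p'}^{-1}.$$
The matrix $\Theta_{p'}$ commutes with $L_X$, so $tMt^{-1}=t_p(w_p^{-1}L_Xw_p)t_p^{-1}$. Since $t_p\equiv1$, the proposition follows.
\end{proof}

\begin{proposition}\label{prop:maximal}
Let $x\in K_F$. Suppose that $L_x$ commutes with $t_p$ and that $\lambda_V(x)\in R$ for all $V$. Then $x\in K_R$.
\end{proposition}

\begin{proof}
Suppose not. Let $\varpi$ be a uniformizer of $R$, and choose $j\geq1$ such that $y=\varpi^jx$ lies in $K_R$ and $y\not\equiv0$. The matrix $L_y$ commutes with $t_p$ and with $\Theta_p=L_{\vartheta_p}$, hence with $w_p$. By Proposition~\ref{prop:frobenius}, $y\equiv y^m$, and so $y\equiv y^{m^i}$ for all $i$. But $\lambda_V(y)\equiv0$ for all $V$, so the powers of $y$ tend to zero $\fp$-adically. Then $y\equiv0$, a contradiction.
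\end{proof}

\subsection{Blocks and Twists}

\begin{theorem}[Block Theorem]\label{thm:blocks}
Let $\cZ$ be the center of a spherical fusion category, and let $p$ be a prime.
\begin{enumerate}[(1)]
\item If $V$ and $W$ are in the same $p$-block, then the order of $\theta_V/\theta_W$ is a power of $p$.
\item The entries of $\Theta_p^{\pm1}$ and $w_p^{\pm1}$ lie in $\bZ[\zeta_{N_p},1/p]$.
\item A set $B\subseteq\cI$ is a union of $p$-blocks if and only if $P_B$ commutes with $w_p$, or equivalently with $\Theta_p$.
\end{enumerate}
In particular, the $p$-blocks do not depend on the choice of $\fp$.
\end{theorem}

\begin{proof}
For a prime $\ell\neq p$, the matrix $\Theta_\ell=L_{\vartheta_\ell}$ commutes with $t_p$. So $\vartheta_\ell\in K_R$ by Proposition~\ref{prop:maximal}. If $V$ and $W$ are in the same $p$-block, evaluating their characters at $\vartheta_\ell$ gives $(\theta_V)_\ell\equiv(\theta_W)_\ell$. Roots of unity of order prime to $p$ are distinct modulo $\fp$, so $(\theta_V)_\ell=(\theta_W)_\ell$. This proves (1).

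We have also shown that $\Theta_\ell$ is integral at every prime ideal not over $\ell$. It has finite order, so the same holds for its inverse. With Proposition~\ref{prop:primary}(3), this proves (2) for every prime.

For (3), put $E=s^{-1}P_Bs=L_{\varepsilon_B}$. If $P_B$ commutes with $\Theta_p=st_ps^{-1}$, then $E$ commutes with $t_p$. By Proposition~\ref{prop:maximal} and Lemma~\ref{lem:idempotent}, $B$ is a union of blocks.

Conversely, let $B$ be a union of blocks, and put $P'=w_pP_Bw_p^{-1}$. Since $s^{-1}=w_pw_{p'}$, Proposition~\ref{prop:frobenius} applied to the idempotent $\varepsilon_B$ gives
$$w_{p'}P_Bw_{p'}^{-1}=w_p^{-1}Ew_p\equiv E=w_{p'}P'w_{p'}^{-1}.$$
By (2), $w_{p'}$ is invertible over $R$. So $P'$ has entries in $R$, and $P'\equiv P_B$. By (2) again, the entries of $P'$ lie in $\bZ[\zeta_{N_p},1/p]$. The field $\bQ(\zeta_{N_p})$ has only one prime over $p$, so these entries are algebraic integers.

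Now $P'$ and all its Galois conjugates are orthogonal projections. A diagonal entry of $P'$ is thus an algebraic integer with all conjugates in $[0,1]$, so it is $0$ or $1$. An orthogonal projection with such a diagonal is a diagonal matrix. The congruence $P'\equiv P_B$ then gives $P'=P_B$.
\end{proof}

\begin{remark}
Statements (1) and (3) hold for any modular category $\cM$, with $\Theta_p=S^{-1}t_pS$. Indeed, the center of $\cM$ is $\cM\boxtimes\cM^{\mathrm{rev}}$, its blocks are the products of blocks of the two factors, and its matrix $\Theta_p$ is $\Theta_p\otimes\overline{\Theta_p}$. Statement (2) also holds for $\cM$: the entries of $\Theta_p$ lie in $\bQ(\zeta_{N_p})$ by Galois symmetry, and by (1) the element $\vartheta_p$ is an integral combination of $\ell$-block idempotents for every $\ell\neq p$. We will only use centers.
\end{remark}

\begin{corollary}[Block Orthogonality]\label{cor:orthogonality}
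Let $B$ be a $p$-block. If $p$ divides the order of $\theta_V$, then
$$\sum_{W\in B}d_W\lambda_V(W)=0.$$
\end{corollary}

\begin{proof}
The matrix $s^{-1}P_Bs$ commutes with $t_p$, so its $(\one,V)$-entry vanishes. This entry is $d_V/D^2$ times the sum above.
\end{proof}

Let $\nu_n(\cC)=\sum_X\dim(X)\nu_n(X)$, where $X$ runs over the simple objects of $\cC$ and $\nu_n$ is the $n$-th Frobenius-Schur indicator. For $\cC=\Rep(G)$ this is the number of solutions of $g^n=1$ in $G$. Shimizu raised the problem of extending Frobenius' divisibility theorem for this number to Hopf algebras \cite{Shi12}. We obtain the following case of it.

\begin{corollary}[Frobenius Divisibility]
If $N_p$ divides $n$, then $\nu_n(\cC)/D$ is integral at every prime over $p$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:indicators} with $V=\one$, we have $\nu_n(\cC)/D=D^{-2}\sum_Vd_V^2\theta_V^n=(\Theta^n)_{\one\one}$. As $\Theta^n=\Theta_{p'}^n$, Theorem~\ref{thm:blocks}(2) applies.
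\end{proof}

\begin{proposition}\label{prop:columns}
Let $B$ be the principal $p$-block. Then $\kappa=D(w_p)_{\one\one}$ is a unit of $R$. For $V,W\in B$, the number $(D/d_V)(w_p)_{WV}$ lies in $R$, and
$$\frac{D}{d_V}(w_p)_{WV}\equiv\kappa\,d_W.$$
\end{proposition}

\begin{proof}
Put $u_V=(D/d_V)w_pV$. Since $w_p=w_{p'}^{-1}s^{-1}$, we have
$$u_V=w_{p'}^{-1}\sum_{X\in\cI}\lambda_V(X^*)X.$$
The matrix $w_{p'}$ is invertible over $R$. So $u_V\in K_R$, and $u_V\equiv u_\one\not\equiv0$ for $V\in B$. As $w_p$ is symmetric,
$$(u_V)_W\equiv(u_\one)_W=d_W(u_W)_\one\equiv d_W(u_\one)_\one=\kappa\,d_W.$$
The vector $u_\one$ is supported on $B$ by Theorem~\ref{thm:blocks}(3), so $\kappa\not\equiv0$.
\end{proof}

\section{Primes Dividing the Dimension Once}\label{Sec: Once}

In this section and the next, $\cC$ is an integral fusion category with its positive spherical structure \cite{ENO05}. Then $D=\FPdim(\cC)$, and the $d_V$ are positive integers dividing $D$. Our aim is to find a nontrivial Tannakian subcategory of $\cZ$. Following \cite{DGNO10}, we call $\cZ$ \emph{anisotropic} if it has none.

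\subsection{Preliminaries}

We use the following known facts. Here $\cL$ is a fusion subcategory of $\cZ$ with centralizer $\cL'$, and sums over $\cL$ run over its simple objects.
\begin{enumerate}[(C1)]
\item Simple objects $V,W$ centralize each other if and only if $S_{VW}=d_Vd_W$. For simple $X$, the sum $\sum_{Y\in\cL}d_Y\lambda_X(Y)$ equals $\dim\cL$ if $X\in\cL'$, and is zero otherwise. If $\cL\cap\cL'$ is trivial, then $\cZ\simeq\cL\boxtimes\cL'$ \cite{Mug03b}.
\item In a symmetric subcategory all twists are $\pm1$, and the objects of twist $1$ form a Tannakian subcategory of index at most $2$ \cite[Corollary 2.50]{DGNO10}.
\item If $\gcd(d_V,d_W)=1$ and $S_{VW}\neq0$, then the double braiding of $V$ and $W$ is a scalar, so $W$ centralizes $V\otimes V^*$ \cite[Lemma 7.1]{ENO11}.
\end{enumerate}

\begin{lemma}\label{lem:tannakian}
Let $Y\neq\one$ be simple with $\theta_Y=1$. If $\lambda_Y(Y)=d_Y$, in particular if $d_Y=1$, then $\cZ$ is not anisotropic.
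\end{lemma}

\begin{proof}
By (C1), $Y$ generates a symmetric subcategory. By (C2), it is Tannakian. If $d_Y=1$, then $S_{YY}=1$ by \eqref{eq:balancing}.
\end{proof}

\begin{lemma}\label{lem:count}
Let $z_1,\dots,z_k$ be nonzero cyclotomic integers with $\sum_i|z_i|^2=n\in\bZ$. Then $k\leq n$. If $k=n$, then $|z_i|=1$ for all $i$.
\end{lemma}

\begin{proof}
By the inequality of arithmetic and geometric means, the average of the Galois conjugates of $|z_i|^2$ is at least $1$, with equality only if $|z_i|^2=1$.
\end{proof}

For a prime $p$, let $\Gamma_p=\Gal(F/\bQ(\zeta_{N_{p'}}))\cong(\bZ/N_p)^\times$.

\begin{lemma}\label{lem:rational}
Each $G_\sigma$ is a permutation matrix, $\sigma\one=\one$, and $d_{\sigma V}=d_V$. For $\sigma\in\Gamma_p$, we have $\sigma(w_p)=G_\sigma w_p$, and $G_\sigma$ commutes with $w_{p'}$. For every set of primes $\pi$, the numbers $(w_\pi)_{\one V}$ are rational.
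\end{lemma}

\begin{proof}
The first statement holds because the row and the column of $s$ indexed by $\one$ are rational and positive. Since $s^{-1}=\overline s$, we have $\sigma(s^{-1})=G_\sigma s^{-1}$. If $\sigma\in\Gamma_p$, then $\sigma$ fixes $w_{p'}$, so $\sigma(w_p)=G_\sigma w_p$. Both $w_p$ and $\sigma(w_p)$ commute with $w_{p'}$, hence so does $G_\sigma$. Finally, $\sigma(w_\pi)$ is $G_\sigma w_\pi$ or $w_\pi$, so $\sigma$ fixes the row of $w_\pi$ indexed by $\one$. The groups $\Gamma_p$ generate $\Gal(F/\bQ)$.
\end{proof}

\begin{lemma}\label{lem:boson}
Let $p$ divide $D$, and let $B$ be the principal $p$-block. Then $w_p$ fixes $P_BA$, and $B$ contains an object $X\neq\one$ with $\theta_X=1$.
\end{lemma}

\begin{proof}
The vector $A$ is fixed by $t$ and $\Theta$, hence by $w_p$. So is $P_BA$, by Theorem~\ref{thm:blocks}(3). If $P_BA=\one$, then $\kappa=D$ in Proposition~\ref{prop:columns}, and this is not a unit. So $B$ contains another summand of $A$.
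\end{proof}

\subsection{The Principal Block}

Let $r$ be a prime with $D_r=r$. We apply \S\ref{Sec: Blocks} with $p=r$. Let $B$ be the principal $r$-block and $\Gamma=\Gamma_r$. By Lemma~\ref{lem:idempotent}, the dimensions of the objects in $B$ are prime to $r$. By Theorem~\ref{thm:blocks}, their twists have $r$-power order. For $V,W\in B$ put
$$U_{VW}=r(w_r)_{VW},\qquad a_W=U_{\one W},\qquad x_W=a_Wd_W.$$

\begin{proposition}\label{prop:U}
The matrix $U$ is symmetric, has entries in $\bZ[\zeta_{N_r}]$, and satisfies $UU^*=r^2$. The group $\Gamma$ preserves $B$, and $\sigma(U_{VW})=U_{\sigma V,W}=U_{V,\sigma W}$ for $\sigma\in\Gamma$. In particular, the $a_W$ are integers and are constant on $\Gamma$-orbits. For $V,V',W,Y\in B$ we have
\begin{align}
U_{VW}&\equiv a_\one d_Vd_W\not\equiv0, \label{eq:U1}\\
\sum_{W\in B}U_{VW}\,\theta_W\,\overline{U_{V'W}}&=r\,\overline{\theta_V\theta_{V'}}\,U_{VV'}, \label{eq:U2}\\
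\sum_{W\in B}U_{VW}\,\overline{\theta_W}\,\lambda_Y(W)&=r\,\theta_V\theta_Y\lambda_Y(V). \label{eq:U3}
\end{align}
\end{proposition}

\begin{proof}
Since $D/d_V$ is $r$ times a unit of $R$, Proposition~\ref{prop:columns} shows that $U$ has entries in $R$ and gives \eqref{eq:U1}. Theorem~\ref{thm:blocks} then gives the integrality of $U$ and the equality $UU^*=r^2$. By \eqref{eq:U1}, $B$ is the support of the rational vector $w_r\one$, so the statements on $\Gamma$ follow from Lemma~\ref{lem:rational}. Equation \eqref{eq:U2} is Proposition~\ref{prop:primary}(2). Equation \eqref{eq:U3} says that $sY$ is an eigenvector of $st_rs^{-1}=t_r^{-1}w_rt_r^{-1}$ with eigenvalue $\theta_Y$.
\end{proof}

Taking all free indices equal to $\one$, we obtain
\begin{equation}\label{eq:row}
\sum_{W\in B}a_W^2=r^2,\qquad \sum_{W\in B}a_W^2\theta_W=ra_\one,\qquad \sum_{W\in B}x_W\overline{\theta_W}=r.
\end{equation}
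Let $Q$ be the $B\times B$ submatrix of $w_{r'}$. It commutes with $U$ and with the restrictions of $t$ and of $G_\sigma$, $\sigma\in\Gamma$, to $\bC^B$. Since $P_B$ commutes with $w_r$,
\begin{equation}\label{eq:SQ}
\overline{S_{VW}}=\frac Dr\,(UQ)_{VW}\qquad (V,W\in B).
\end{equation}

\begin{lemma}\label{lem:divides}
Let $V\in B$ with $a_V=\pm1$. Suppose that the objects of $B$ with twist $\theta_V$ form a single $\Gamma$-orbit $O$. If $W\in B$ and $\sum_{V'\in O}U_{WV'}=\pm1$, then $d_W$ divides $d_V$.
\end{lemma}

\begin{proof}
Up to a scalar, $\sum_{V'\in O}V'$ is the only vector in $\bC^B$ that is fixed by $\Gamma$ and has $t$-eigenvalue $\theta_V$. So it is an eigenvector of $Q$. By \eqref{eq:SQ}, there is a constant $c$ such that $\sum_{V'\in O}\overline{S_{WV'}}=c\sum_{V'\in O}U_{WV'}$ for all $W\in B$. The case $W=\one$ gives $c=\pm d_V$. The left side is always divisible by $d_W$.
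\end{proof}

\begin{lemma}\label{lem:consecutive}
Let $Y\in B$ with $Y\neq\one$ and $\theta_Y=1$. Suppose that $d_Y+1$ is prime to $r$ and divides $\lambda_Y(Y)+1$. Then $\cZ$ is not anisotropic.
\end{lemma}

\begin{proof}
The quotient $(\lambda_Y(Y)+1)/(d_Y+1)$ is an algebraic integer. It is congruent to $1$, since $Y\in B$, so it is nonzero. The conjugates of $\lambda_Y(Y)$ are eigenvalues of $L_Y$, so they have modulus at most $d_Y$. Hence all conjugates of the quotient have modulus at most $1$, and therefore exactly $1$. This forces $\lambda_Y(Y)=d_Y$, and Lemma~\ref{lem:tannakian} applies.
\end{proof}

\begin{lemma}\label{lem:three}
Let $r\in\{2,3\}$, and let $x,y,z$ be integers prime to $r$ with $x+y+z=1$. If $x$ and $y$ divide $z$, then $|x|=1$ or $|y|=1$.
\end{lemma}

\begin{proof}
The integers $x$ and $y$ are coprime, so $|xy|\leq|z|\leq|x|+|y|+1$. Thus $(|x|-1)(|y|-1)\leq2$. If $|x|,|y|>1$, then $\{|x|,|y|\}=\{2,3\}$, which contains $r$.
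\end{proof}

\subsection{The Primes Two and Three}

\begin{theorem}\label{thm:two}
If $D_2=2$, then $\cZ$ has an invertible object $X\neq\one$ with $\theta_X=1$. In particular, $\cZ$ is not anisotropic.
\end{theorem}

\begin{proof}
The $a_W$ are odd and their squares sum to $4$. So $B=\{\one,X,Y,V\}$ and $a_W=\pm1$ for all $W\in B$. By Lemma~\ref{lem:count}, all entries of $U$ have modulus $1$. By Lemma~\ref{lem:boson}, we may assume that $\theta_X=1$. The second equation in \eqref{eq:row} reads $2+\theta_Y+\theta_V=2a_\one$, so $a_\one=1$ and $\theta_V=-\theta_Y$. The third reads
$$x_X+\overline{\theta_Y}(x_Y-x_V)=1.$$
If $\theta_Y$ is not real, then $x_X=1$, and $X$ is invertible.

Otherwise we may assume that $\theta_Y=1$ and $\theta_V=-1$. Then $V$ is fixed by $\Gamma$, so $U_{WV}=\pm1$ for all $W\in B$. By Lemma~\ref{lem:divides}, $x_X$ and $x_Y$ divide $x_V$. By Lemma~\ref{lem:three}, $X$ or $Y$ is invertible.
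\end{proof}

\begin{theorem}\label{thm:three}
If $D_3=3$, then $\cZ$ is not anisotropic.
\end{theorem}

\begin{proof}
Let $\omega=\zeta_3$. Let $B_0,B_+,B_-$ be the sets of objects of $B$ with twist $1,\omega,\overline\omega$, and let $B_*$ be the rest of $B$. Each of these sets is stable under $\Gamma$.

The group $\Gamma$ has order $2\cdot3^j$. Let $\Delta$ be its subgroup of order $3^j$, which is the stabilizer of $\omega$. For $W\in B_*$ the order of $\theta_W$ is at least $9$, so $\sum_{\sigma\in\Delta}\sigma^2(\theta_W)=0$. Hence the $\Delta$-orbits in $B_*$ have size at least $3$, and
\begin{equation}\label{eq:wild}
\sum_{W\in B_*}g(W)\,\theta_W^{\pm1}=0\quad\text{for every $\Delta$-invariant function $g$.}
\end{equation}
If $V$ is fixed by $\Delta$, then $U_{VW}$ and $\lambda_V(W)$ are $\Delta$-invariant functions of $W$.

For $u\in\bC^B$ and $i\in\{0,+,-,*\}$, put $n_i(u)=\sum_{W\in B_i}|u_W|^2$. The entries of $a=(a_W)$ lie in $\{\pm1,\pm2\}$. By \eqref{eq:row} and \eqref{eq:wild}, there is an integer $n\geq0$ such that
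$$n_+(a)=n_-(a)=n,\qquad n_0(a)=3a_\one+n,\qquad n_*(a)=9-3a_\one-3n.$$
Lemma~\ref{lem:boson} gives $n_0(a)>a_\one^2$, and clearly $n_*(a)\geq0$. This leaves five cases:
$$\begin{array}{c|c|c|c|c|c}
\text{case} & 1&2&3&4&5\\ \hline
(a_\one,n) & (2,0)&(2,1)&(1,0)&(1,1)&(1,2)\\ \hline
(n_0(a),n_*(a)) & (6,3)&(7,0)&(3,6)&(4,3)&(5,0)
\end{array}$$
Note that if $|B|=9$, then all entries of $U$ have modulus $1$ by Lemma~\ref{lem:count}. In that situation $\sum_W\theta_W=3a_\one$, and \eqref{eq:U2} with $V'=V$ gives
\begin{equation}\label{eq:diagonal}
U_{VV}=a_\one\theta_V^2.
\end{equation}

\smallskip
\noindent\emph{Case 1.} Here $B_0=\{\one,X,Y\}$ with $a_X,a_Y=\pm1$, and $\Delta$ fixes $X$ and $Y$. By \eqref{eq:row} and \eqref{eq:wild}, $x_X+x_Y=1$. So we may assume that $a_X=1$, $a_Y=-1$ and $d_X=d_Y+1$. Equation \eqref{eq:U3} with $V=\one$ gives $\lambda_Y(Y)+1=\lambda_Y(X)$. This is divisible by $d_X$, because $d_Y\lambda_Y(X)=d_X\lambda_X(Y)$. Lemma~\ref{lem:consecutive} applies.

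\smallskip
\noindent\emph{Case 2.} Here $B_0=\{\one,X,Y,T\}$, $B_\pm=\{V_\pm\}$, and $a_W=\pm1$ for $W\neq\one$. The object $V_+$ is fixed by $\Gamma$, so the column $u=UV_+$ has entries in $\{\pm1,\pm2\}$. By \eqref{eq:U2},
$$n_0(u)+n_+(u)\omega+n_-(u)\overline\omega=3\omega\,U_{V_+V_+}.$$
Hence $n_0(u)=n_-(u)\leq4$, and $u_W=\pm1$ for the four objects $W\in B_0$. By \eqref{eq:row}, $x_{V_+}=x_{V_-}=:z$ and
$$x_X+x_Y+x_T=z+1.$$
By Lemma~\ref{lem:divides}, $x_X,x_Y,x_T$ divide $z$. By \eqref{eq:U1}, $x_W\equiv2d_W^2\equiv2\bmod3$ for all $W\in B$. So the three quotients $z/x_X$, $z/x_Y$, $z/x_T$ are congruent to $1$ modulo $3$.

Suppose that none of them is $1$. Then their reciprocals are at most $1/4$, so $1+1/z\leq3/4$ and $z\in\{-1,-4\}$. Either value forces $x_X=-1$, and Lemma~\ref{lem:tannakian} applies.

So we may assume that $x_T=z$. Then $x_X+x_Y=1$, and we may assume that $a_X=1$, $a_Y=-1$ and $d_X=d_Y+1$. Equation \eqref{eq:U3} with $V=\one$ gives
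$$\lambda_Y(Y)+1=\sum_{W\in\{X,T,V_+,V_-\}}a_W\overline{\theta_W}\lambda_Y(W).$$
For each of these $W$, $d_X$ divides $d_W$ and $d_Y\lambda_Y(W)=d_W\lambda_W(Y)$. So $d_X$ divides the right side, and Lemma~\ref{lem:consecutive} applies.

\smallskip
\noindent\emph{Case 3.} Here $|B_0|=3$, and $\Delta$ fixes each object of $B_0$. A $\Delta$-orbit in $B_*$ with $a_W=\pm2$ would contribute at least $12$ to $n_*(a)$. So $|B_*|=6$ and $|B|=9$. Let $U_0$ be the $B_0\times B_0$ submatrix of $U$. By \eqref{eq:U2} and \eqref{eq:wild}, $U_0U_0^*=3U_0$. So $U_0/3$ is an orthogonal projection, and it has rank one by \eqref{eq:diagonal}. By \eqref{eq:U3} with $Y=\one$, it fixes the vector $(d_W)_{W\in B_0}$. This vector is then proportional to a column of $U_0$, so $d_W=1$ for all $W\in B_0$. Lemma~\ref{lem:tannakian} applies.

\smallskip
\noindent\emph{Case 4.} Here $|B|=9$ and $B_+=\{V\}$. The object $V$ is fixed by $\Gamma$, so $U_{VV}$ is rational. This contradicts \eqref{eq:diagonal}.

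\smallskip
\noindent\emph{Case 5.} Here $B_0$ has two or five objects. Suppose first that $B_0=\{\one,X\}$ with $a_X=\pm2$. Write $P_BA=\one+kX$ with $k\geq0$. By Lemma~\ref{lem:boson}, $1+ka_X=3$, so $k=1$. The vector $\one$ is not fixed by $w_3$. So $\one+X$ spans the space of vectors in $\bC^B$ fixed by $t$ and $w_3$, and it is an eigenvector of $Q$. By \eqref{eq:SQ}, $1+d_X=d_X+\overline{S_{XX}}$. Since $d_X$ divides $S_{XX}$, we get $d_X=1$, and Lemma~\ref{lem:tannakian} applies.

Suppose now that $|B_0|=5$, so that $|B|=9$. By \eqref{eq:diagonal}, no object of $B_\pm$ is fixed by $\Gamma$. So $B_+=\{V,V'\}$ and $B_-$ are $\Gamma$-orbits of size two. As $\Delta$ fixes $V$, the numbers $U_{WV}$ are sixth roots of unity, and $U_{WV'}=\overline{U_{WV}}$. The vector $c=U(V+V')$ therefore has entries in $\{\pm1,\pm2\}$, with $c_\one=\pm2$ and $c_V=c_{V'}=-1$. From $UU^*=9$ and \eqref{eq:U2} we get
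$$\sum_Wc_W^2=18,\qquad\sum_Wc_W^2\theta_W=3\omega(c_V+c_{V'})=-6\omega.$$
Hence $n_0(c)=8$, and $c_W=\pm1$ for the four objects $W\neq\one$ of $B_0$. By Lemma~\ref{lem:divides}, their dimensions divide $d_V$. None of them is fixed by $\Gamma$, since $U_{WV}$ is not real. As $4$ does not divide $|\Gamma|$, they form two orbits of size two. Let $X$ and $Y$ represent these orbits. The third equation in \eqref{eq:row} shows that $x_W$ takes the same value on $B_-$ as on $B_+$, and that $x_X+x_Y-x_V=1$. By Lemma~\ref{lem:three}, $X$ or $Y$ is invertible, and Lemma~\ref{lem:tannakian} applies.
\end{proof}

\section{Dimensions with Three Prime Divisors}\label{Sec: Three}

In this section, we use block orthogonality to find a simple object of prime power dimension in the center. By \cite[Corollary 7.2]{ENO11}, such an object yields a nontrivial symmetric subcategory. We need a Tannakian one, so we first give a variant of that argument; compare \cite[Proposition 7.4]{ENO11}.

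\begin{lemma}\label{lem:burnside}
Suppose that $\cZ$ has a simple object $X$ with $d_X=q^k>1$, where $q$ is an odd prime or $d_X=q=2$. Then $\cZ$ is not anisotropic.
\end{lemma}

\begin{proof}
Suppose that $\cZ$ is anisotropic. By (C2), its symmetric subcategories have dimension at most $2$. The summands of $X\otimes X^*$ centralize all invertible objects, and the invertible summands have multiplicity one and form a group. If $d_X=2$, it follows that $X\otimes X^*$ has a simple summand of dimension $2$ or $3$, and we replace $X$ by this summand. So we may assume that $q$ is odd or that $X$ centralizes all invertible objects.

Let $\cL$ be the fusion subcategory generated by $X\otimes X^*$, and let $\cE=\cL\cap\cL'$. Then $\cE$ is trivial, or has simple objects $\one,f$ with $\theta_f=-1$. Since $d_X^2\geq4$, we have $\cL\neq\cE$, and so $X\notin\cL'$. By (C3),
\begin{equation}\label{eq:vanishing}
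q\mid d_Y\quad\text{or}\quad\lambda_X(Y)=0\qquad\text{for every simple $Y\in\cL$ outside $\cE$.}
\end{equation}

Suppose first that $X$ centralizes $\cE$. By (C1), $\sum_{Y\in\cL}d_Y\lambda_X(Y)=0$. The group of simple objects of $\cE$ acts freely on the simple objects of $\cL$, because $\theta_{f\otimes Y}=-\theta_Y$. The terms of the sum are constant on its orbits. Summing over representatives and using \eqref{eq:vanishing}, we find that $q$ divides $1$, a contradiction.

Otherwise $q$ is odd, $f\in\cE$ and $\lambda_X(f)=-1$. Put $g_\pm=\sum_{Y\in\cL}d_Y\theta_Y^{\pm1}Y$. By \eqref{eq:balancing}, the coefficient of a simple object $T\in\cL$ in $g_-g_+$ is $\theta_T\sum_{Y\in\cL}d_YS_{YT}$. So (C1) gives $g_-g_+=(\dim\cL)(\one-f)$. Applying $\lambda_X$, we obtain
$$|\lambda_X(g_+)|^2=2\dim\cL.$$
By \eqref{eq:vanishing}, $\lambda_X(g_+)\equiv2\bmod q$. So $q$ does not divide $\dim\cL$. The dimension of a simple object of the braided category $\cL$ divides $\dim\cL$, since $\cL$ embeds in its own center. Now \eqref{eq:vanishing} gives $\lambda_X(g_+)=2$. Then $\dim\cL=2$ and $\cL=\cE$, a contradiction.
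\end{proof}

\begin{proposition}\label{prop:coprime}
Suppose that $\cZ$ is anisotropic. Let $r$ be a prime dividing $D$, and let $p\neq r$ be a prime. Then the principal $r$-block $B$ contains a non-invertible object of dimension prime to $p$.
\end{proposition}

\begin{proof}
The twist is a quadratic form on the group of invertible objects. By Lemma~\ref{lem:tannakian}, it takes the value $1$ only at $\one$. Let $H$ be the Sylow $r$-subgroup of this group, and let $\cH$ be the subcategory it generates.

For $h\in H$ and $X\in\cI$, the number $\lambda_h(X)/d_X$ is a root of unity of $r$-power order. So $H\subseteq B$. Conversely, let $g\in B$ be invertible, with $r'$-component $g'$. Then $\theta_{g'}=(\theta_g)_{r'}=1$ by Theorem~\ref{thm:blocks}(1), so $g'=\one$. Thus $H$ is the set of invertible objects in $B$.

We claim that $\cH'$ has a simple object $V$ with $(\theta_V)_r\neq1$. If $\cH\cap\cH'$ is nontrivial, any of its simple objects other than $\one$ will do. Otherwise $\cZ\simeq\cH\boxtimes\cH'$. If the claim fails, then $t_r$ and $\Theta_r$ act only on the first factor, so $P_H$ commutes with $\Theta_r$. By Theorem~\ref{thm:blocks}(3), $B=H$. This contradicts Lemma~\ref{lem:boson}.

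For such a $V$, Corollary~\ref{cor:orthogonality} gives
$$|H|+\sum_{W\in B\setminus H}d_W\lambda_V(W)=0.$$
As $p$ does not divide $|H|$, it does not divide all the $d_W$ in this sum.
\end{proof}

\begin{lemma}\label{lem:four}
If $D_2=4$, then the principal $2$-block $B$ contains at most one object of even dimension.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:idempotent}, no object of $B$ has dimension divisible by $4$. Let $k_0$ and $k_1$ be the numbers of objects of odd and of even dimension in $B$, and suppose that $k_1\geq1$.

For $W\in B$ of even dimension, put $z_W=2w_2W$. By Theorem~\ref{thm:blocks} and Proposition~\ref{prop:columns}, the entries of $z_W$ are algebraic integers, and those at the odd-dimensional objects of $B$ are units at $2$. Its squared norm is $4$, so $k_0\leq4$ by Lemma~\ref{lem:count}.

Similarly, $4w_2\one$ is an integer vector supported on $B$ with squared norm $16$. Its entry at an object of odd dimension is odd. Its entry at an object $W$ of even dimension is $2(z_W)_\one$, which is twice an odd integer. So $k_0+4k_1\equiv0\bmod8$. Hence $k_0=4$ and $k_1$ is odd.

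By Lemma~\ref{lem:count} again, each $z_W$ is supported on the four objects of odd dimension. So $(w_2)_{WW'}=0$ for all $W,W'\in B$ of even dimension. By Proposition~\ref{prop:primary}(2), $(w_2t_2w_2^{-1})_{WW'}=0$ as well, which says that $t_2z_W$ is orthogonal to $z_{W'}$. The $2k_1$ vectors $z_W$ and $t_2z_W$ are thus pairwise orthogonal in a space of dimension $4$. So $k_1\leq2$, and $k_1=1$.
\end{proof}

\begin{theorem}\label{thm:threeprimes}
Let $p,q,r$ be distinct primes and $a,b\geq0$. Suppose that $D=p^aq^br$, or that $r=2$ and $D=4p^aq^b$. Then $\cZ$ is not anisotropic.
\end{theorem}

\begin{proof}
Suppose that it is. By Proposition~\ref{prop:coprime}, the principal $r$-block contains non-invertible objects $X$ and $X'$ with $p\nmid d_X$ and $q\nmid d_{X'}$.

If $D=p^aq^br$, then both dimensions are prime to $r$ by Lemma~\ref{lem:idempotent}. So $d_X$ is a power of $q$ and $d_{X'}$ is a power of $p$, and one of these primes is odd.

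If $D=4p^aq^b$ and one of $d_X,d_{X'}$ is odd, then it is a power of an odd prime. If both are even, then $X=X'$ by Lemma~\ref{lem:four}, and $d_X=2$.

In each case we contradict Lemma~\ref{lem:burnside}.
\end{proof}

\section{Applications and Conclusions}\label{Sec: Application}

In this section, we return to the three questions of the introduction.

\subsection{Weakly Group-Theoretical Categories}

\begin{theorem}\label{thm:wgt}
Let $\cC$ be a fusion category over $\bC$ whose Frobenius-Perron dimension is an integer $D$. Then $\cC$ is weakly group-theoretical in each of the following cases, where $p,q$ are primes and $a,b\geq0$:
\begin{enumerate}[(1)]
\item $D$ divides $6p^aq^br$ for a prime $r\geq5$;
\item $D$ divides $12p^aq^b$;
\item $D<1260$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first check that $D$ has at most two prime divisors, or satisfies the hypothesis of one of Theorems~\ref{thm:two}, \ref{thm:three} and~\ref{thm:threeprimes}. In cases (1) and (2), let $c$ be the largest divisor of $D$ prime to $pq$. Then $c$ is divisible exactly once by $2$ or by $3$, or $c\in\{1,r,4\}$, as required. For (3), suppose that $D$ has at least three prime divisors and satisfies none of the hypotheses. If it has exactly three, then $D\geq2^3\cdot3^2\cdot5^2=1800$. If it has more, then $D\geq2^2\cdot3^2\cdot5\cdot7=1260$.

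Each of the three conditions passes to divisors, so we use induction on $D$. The class of weakly group-theoretical categories is closed under group extensions and Morita equivalence \cite[Proposition 4.1]{ENO11}. If $\cC$ is not integral, it is an extension of an integral category by a nontrivial group \cite[Theorem 3.10]{GN08}, and we conclude by induction. If $D$ has at most two prime divisors, we conclude by \cite[Theorem 1.6]{ENO11}.

Otherwise $\cZ$ contains a Tannakian subcategory $\cE\simeq\Rep(G)$ with $G\neq1$. The de-equivariantization of $\cE'$ by $\cE$ is a non-degenerate braided category of dimension $D^2/|G|^2$. It is Witt equivalent to $\cZ$, so it is the center of a fusion category $\cD$ \cite[Propositions 5.4 and 5.8]{DMNO13}. By \cite[Theorem 1.3]{ENO11}, $\cC$ is then Morita equivalent to a $G$-extension of $\cD$. The number $\FPdim(\cD)=D/|G|$ is a rational algebraic integer, hence a proper divisor of $D$. By induction $\cD$ is weakly group-theoretical, and so is $\cC$.
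\end{proof}

\subsection{Simple Integral Fusion Categories}

Recall that a nontrivial fusion category is \emph{simple} if it has no nontrivial proper fusion subcategory.

\begin{theorem}\label{thm:simple}
Let $\cC$ be a simple integral fusion category over $\bC$ of dimension $D$. Suppose that $D_2=2$, or $D_3=3$, or $D$ is as in Theorem~\ref{thm:threeprimes}. Then $\cC$ is pointed of prime dimension, or $\cC\simeq\Rep(G)$ for a finite simple group $G$.
\end{theorem}

\begin{proof}
The center contains a Tannakian subcategory $\Rep(G_0)$ with $G_0\neq1$. Its image under the forgetful functor generates either the trivial subcategory or $\cC$. In the first case, $\cC$ is faithfully graded by $G_0$ \cite[Proposition 2.9]{ENO11}. By simplicity, $\cC$ is then pointed of prime dimension.

In the second case, $\cC$ is the image of a central functor from $\Rep(G_0)$. So it is the category of modules over a connected \'etale algebra in $\Rep(G_0)$ \cite[Lemma 3.5]{DMNO13}. Such an algebra is the algebra of functions on $G_0/G$ for a subgroup $G$, and then $\cC\simeq\Rep(G)$. The group $G$ is simple because $\cC$ is.
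\end{proof}

\begin{remark}
The $30$ non group-like simple fusion rings listed in \cite{LPW21} have dimensions $210$, $360$, $660$, $990$, $1260$, $1320$ and $7980$. Theorem~\ref{thm:simple} applies to all these numbers except $1260$. So the dimension alone excludes a complex categorification of $28$ of the rings. These include the two that pass the Schur product criterion, which were first excluded in \cite{LPR22}.
\end{remark}

\subsection{A Criterion on Formal Codegrees}

Let $\cC$ be an integral fusion category. For a set of primes $\pi$, put
$$\rho_\pi=1-(w_\pi)_{\one\one}=\sum_{V\in\cI}\frac{d_V^2}{D^2}\bigl(1-(\theta_V)_\pi\bigr).$$
For $\cC=\Rep(G)$, this is the proportion of elements of $G$ whose order is divisible by a prime in $\pi$.

\begin{proposition}\label{prop:rho}
Let $p\in\pi$ divide $D$. Then $\rho_\pi\geq1/(cD_p)$, where we may take $c=4$ in general, $c=p/(p-2)$ if $p$ is odd, and $c=2$ if $2\notin\pi$.
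\end{proposition}

\begin{proof}
By Lemma~\ref{lem:rational}, $\rho_\pi$ is rational. Averaging its definition over the Galois group gives
$$\rho_\pi=\sum_V\frac{d_V^2}{D^2}\,g(n_V),\qquad g(n)=1-\frac{\mu(n)}{\varphi(n)}\geq0,$$
where $n_V$ is the order of $(\theta_V)_\pi$, and $\mu,\varphi$ are the functions of M\"obius and Euler. The same formula with $(n_V)_p$ in place of $n_V$ computes $\rho_p$. By Theorem~\ref{thm:blocks}(2) and Proposition~\ref{prop:columns}, the denominator of $\rho_p$ is exactly $D_p$. So $\rho_p\geq1/D_p$.

It remains to show that $g(n_p)\leq c\,g(n)$ for every $\pi$-number $n$. This is clear if $p\nmid n$, if $n=p$, or if $p^2\mid n$. Otherwise $g(n_p)=p/(p-1)$ and $g(n)\geq1-1/\varphi(n)$. We have $\varphi(n)\geq2$, $\varphi(n)\geq p-1$, and $\varphi(n)\geq2(p-1)$ when $n$ is odd. These three bounds give the three values of $c$.
\end{proof}

\begin{theorem}[Codegree Criterion]\label{thm:criterion}
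Let $\cR$ be an integral fusion ring of dimension $D$, and let $\pi$ be a set of primes dividing $D$. Suppose that for every irreducible representation $E\neq\FPdim$ of $\cR$, the formal codegree $f_E$ is a $\pi$-number or a $\pi'$-number. Let $\Sigma$ be the set of those $E\neq\FPdim$ for which it is a $\pi$-number. If $\cR$ has a complex categorification, then for every $p\in\pi$,
$$\sum_{E\in\Sigma}\frac{\dim E}{f_E}\geq\frac1{cD_p},$$
with $c$ as in Proposition~\ref{prop:rho}.
\end{theorem}

\begin{proof}
Write $A=\one+A_1+A_2$, where $A_1=\sum_{E\in\Sigma}(\dim E)A_E$. If a prime $\ell$ does not divide $f_E$, then $\{A_E\}$ is an $\ell$-block by Lemma~\ref{lem:idempotent}. So $A_E$ is an eigenvector of $w_\ell$. Its twist is trivial, so it is fixed by $\Theta_\ell=w_\ell t_\ell w_\ell^{-1}$, and hence by $w_\ell$.

Thus $w_\pi A_2=A_2$ and $w_\pi A_1=w_\pi w_{\pi'}A_1=s^{-1}A_1$. Comparing the coefficients of $\one$ in $w_\pi A=A$, we get
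$$(w_\pi)_{\one\one}+\sum_{E\in\Sigma}\frac{\dim E}{f_E}=1.$$
So the sum equals $\rho_\pi$, and Proposition~\ref{prop:rho} applies.
\end{proof}

\subsection{Interpolated Fusion Rings of Lie Type}

For an integer $q\geq2$, let $\cR_q$ be the commutative integral fusion ring whose character table is the generic character table of $\PSL(2,q)$ \cite[Theorem 4.1]{LPR23}. It is simple for $q\geq4$. Put $k=\gcd(2,q-1)$. We need the following data from the tables in \cite[\S3]{LPR23}. The dimension of $\cR_q$ is $q(q^2-1)/k$. Among the characters other than $\FPdim$, exactly $k$ have formal codegree $q$, and the formal codegrees of the others divide $q-1$ or $q+1$.

\begin{theorem}\label{thm:psl}
The fusion ring $\cR_q$ has a complex categorification if and only if $q$ is a prime power.
\end{theorem}

\begin{proof}
If $q$ is a prime power, then $\Rep(\PSL(2,q))$ is a categorification. Suppose that $\cR_q$ has a categorification and that $q$ is not a prime power. We apply Theorem~\ref{thm:criterion} to the set $\pi$ of primes dividing $q$. For $p\in\pi$ we have $D_p=q_p$, so
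$$q/q_p\leq ck.$$
If $q$ is odd, we may take $c=2$, and $q/q_p\leq4$. For the smallest prime $p$ dividing $q$ we have $q/q_p\geq5$, a contradiction.

If $q$ is even, then $k=1$. For an odd prime $p$ dividing $q$, the even number $q/q_p$ is at most $p/(p-2)$. So $p=3$ and $q=2q_3$. The prime $2$ gives $q_3\leq4$, hence $q=6$. Now $D=210$, and Theorem~\ref{thm:simple} would produce a simple group of order $210$. There is none, since a group whose order is twice an odd number has a subgroup of index two.
\end{proof}

\begin{remark}
The case $q=6$ was proved in \cite{LPR22} by a study of the associativity equations. Etingof, Gelaki and Ostrik proved the corresponding statement for the character rings of the affine groups $\mathbb{F}_q\rtimes\mathbb{F}_q^\times$ \cite[Corollary 7.4]{EGO04}. As reported in \cite{LPR23}, Etingof pointed to that result as a reason for caution about the rings $\cR_q$.
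\end{remark}

The question of Etingof, Nikshych and Ostrik remains open. By Theorem~\ref{thm:wgt} and its proof, a counterexample of minimal dimension has dimension at least $1260$, and neither $2$ nor $3$ divides that dimension exactly once. Our arguments end by finding objects of coprime dimensions in one principal block, and this step is what limits them. For example, no two nontrivial characters in the principal $7$-block of $A_7$ have coprime degrees.

\begin{question}
Let $\cC$ be an integral fusion category, and suppose that some prime divides $\FPdim(\cC)$ exactly once. Does the center of $\cC$ contain a nontrivial Tannakian subcategory?
\end{question}

\begin{thebibliography}{DMNO13}

\bibitem[ABDP25]{ABDP25} M.A. Alekseyev, W. Bruns, J. Dong and S. Palcoux, \emph{Classifying integral Grothendieck rings up to rank 5 and beyond}, arXiv:2507.07023.

\bibitem[Bra42]{Bra42} R. Brauer, \emph{On groups whose order contains a prime number to the first power I}, Amer. J. Math. \textbf{64} (1942), 401--420.

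\bibitem[BT45]{BT45} R. Brauer and H.-F. Tuan, \emph{On simple groups of finite order I}, Bull. Amer. Math. Soc. \textbf{51} (1945), 756--766.

\bibitem[BNRW16]{BNRW16} P. Bruillard, S.-H. Ng, E.C. Rowell and Z. Wang, \emph{Rank-finiteness for modular categories}, J. Amer. Math. Soc. \textbf{29} (2016), 857--881.

\bibitem[DMNO13]{DMNO13} A. Davydov, M. M\"uger, D. Nikshych and V. Ostrik, \emph{The Witt group of non-degenerate braided fusion categories}, J. Reine Angew. Math. \textbf{677} (2013), 135--177.

\bibitem[DLN15]{DLN15} C. Dong, X. Lin and S.-H. Ng, \emph{Congruence property in conformal field theory}, Algebra Number Theory \textbf{9} (2015), 2121--2166.

\bibitem[DNV15]{DNV15} J. Dong, S. Natale and L. Vendramin, \emph{Frobenius property for fusion categories of small integral dimension}, J. Algebra Appl. \textbf{14} (2015), arXiv:1209.1726.

\bibitem[DGNO10]{DGNO10} V. Drinfeld, S. Gelaki, D. Nikshych and V. Ostrik, \emph{On braided fusion categories I}, Selecta Math. \textbf{16} (2010), 1--119.

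\bibitem[EGNO15]{EGNO15} P. Etingof, S. Gelaki, D. Nikshych and V. Ostrik, \emph{Tensor categories}, Math. Surveys Monogr. \textbf{205}, Amer. Math. Soc., 2015.

\bibitem[EGO04]{EGO04} P. Etingof, S. Gelaki and V. Ostrik, \emph{Classification of fusion categories of dimension $pq$}, Int. Math. Res. Not. (2004), no. 57, 3041--3056.

\bibitem[ENO05]{ENO05} P. Etingof, D. Nikshych and V. Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005), 581--642.

\bibitem[ENO11]{ENO11} P. Etingof, D. Nikshych and V. Ostrik, \emph{Weakly group-theoretical and solvable fusion categories}, Adv. Math. \textbf{226} (2011), 176--205.

\bibitem[GN08]{GN08} S. Gelaki and D. Nikshych, \emph{Nilpotent fusion categories}, Adv. Math. \textbf{217} (2008), 1053--1071.

\bibitem[KSZ06]{KSZ06} Y. Kashina, Y. Sommerh\"auser and Y. Zhu, \emph{On higher Frobenius-Schur indicators}, Mem. Amer. Math. Soc. \textbf{181} (2006), no. 855.

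\bibitem[LPR22]{LPR22} Z. Liu, S. Palcoux and Y. Ren, \emph{Triangular prism equations and categorification}, arXiv:2203.06522.

\bibitem[LPR23]{LPR23} Z. Liu, S. Palcoux and Y. Ren, \emph{Interpolated family of non group-like simple integral fusion rings of Lie type}, Internat. J. Math. \textbf{34} (2023), arXiv:2102.01663.

\bibitem[LPW21]{LPW21} Z. Liu, S. Palcoux and J. Wu, \emph{Fusion bialgebras and Fourier analysis: analytic obstructions for unitary categorification}, Adv. Math. \textbf{390} (2021), arXiv:1910.12059.

\bibitem[M\"ug03a]{Mug03a} M. M\"uger, \emph{From subfactors to categories and topology II: The quantum double of tensor categories and subfactors}, J. Pure Appl. Algebra \textbf{180} (2003), 159--219.

\bibitem[M\"ug03b]{Mug03b} M. M\"uger, \emph{On the structure of modular categories}, Proc. London Math. Soc. \textbf{87} (2003), 291--308.

\bibitem[Nat14]{Nat14} S. Natale, \emph{On weakly group-theoretical non-degenerate braided fusion categories}, J. Noncommut. Geom. \textbf{8} (2014), 1043--1060.

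\bibitem[NS07]{NS07} S.-H. Ng and P. Schauenburg, \emph{Frobenius-Schur indicators and exponents of spherical categories}, Adv. Math. \textbf{211} (2007), 34--71.

\bibitem[NS10]{NS10} S.-H. Ng and P. Schauenburg, \emph{Congruence subgroups and generalized Frobenius-Schur indicators}, Comm. Math. Phys. \textbf{300} (2010), 1--46.

\bibitem[Ost15]{Ost15} V. Ostrik, \emph{Pivotal fusion categories of rank 3}, Mosc. Math. J. \textbf{15} (2015), 373--396.

\bibitem[Sch26]{Sch26} A. Schopieray, \emph{The dimension block of a spherical fusion category}, arXiv:2609.35287.

\bibitem[Shi12]{Shi12} K. Shimizu, \emph{Some computations of Frobenius-Schur indicators of the regular representations of Hopf algebras}, Algebr. Represent. Theory \textbf{15} (2012), 325--357.

\end{thebibliography}

\end{document}
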